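\documentclass[conference]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\U}{\mathbb U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\bal}[2]{\langle #1,#2\rangle}
\newcommand{\EqRT}{\mathsf{EqRT}}
\newcommand{\EXPSPACE}{\mathbf{EXPSPACE}}

\begin{document}

\title{Equivalence of Real-Time Deterministic Pushdown Automata in Exponential Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that language equivalence of real-time deterministic pushdown automata is decidable in exponential space, and that two inequivalent automata are distinguished by a word of doubly exponential length. The problem has been known to be decidable since the 1980s, but the best published bound that we are aware of is a tower of exponentials. The main ingredient is a zero estimate that combines the singly exponential degree of a commutative algebraic system with linear algebra over a skew field. It yields a singly exponential bound on the stack heights along a shortest distinguishing word, for as long as the bottom of the stack is observable. When the bottom ceases to be observable, we show that the stack can be replaced by a cyclic graph of exponential size.
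\end{abstract}

\section{Introduction}

This paper uses algebraic power series to study pushdown automata. As an example of the connection, take a stack symbol $X$ that is replaced by $XX$ on reading $a$ and is popped on reading $b$. The words that remove $X$ from the stack, counted by length, have a generating function $y(z)$ satisfying $y=z+zy^2$. In the same way, every deterministic pushdown automaton (DPDA) gives rise to a proper system of polynomial equations.

Balaji, Clemente, Nosan, Shirmohammadi and Worrell~\cite{BCNSW} proved that a nonzero series defined by such a system has at most singly exponential order. They deduced that multiplicity equivalence of context-free grammars, restricted to a given bounded language, lies in the counting hierarchy. The restriction is needed because commuting variables forget the order of the letters. As they point out, the unrestricted problem is open and generalises DPDA equivalence. Even for DPDAs, the published upper bound is non-elementary.

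We show that a commutative degree bound can control a problem in which the order of the letters matters. A DPDA is \emph{real-time} if it has no $\varepsilon$-moves. The problem $\EqRT$ is: \emph{given two real-time DPDAs, accepting by final state or by empty stack, decide whether they accept the same language.} In the statements below, $Q$ and $\Gamma$ are the states and stack symbols of the disjoint union of the two automata, in the normal form of Section~\ref{sec:automata}.

\begin{theorem}\label{thm:main}
$\EqRT$ lies in $\EXPSPACE$. Two inequivalent real-time DPDAs are distinguished by a word of length at most $2^{2^{O(|Q|^4|\Gamma|)}}$.
\end{theorem}

The proof rests on a bound on stack heights, which is simplest to state for acceptance by empty stack.

\begin{theorem}\label{thm:height}
Consider two inequivalent real-time DPDAs that start with one stack symbol and accept by empty stack. Along every shortest word accepted by exactly one of them, both stacks have height at most $2^{O(|Q|^2|\Gamma|)}$.
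\end{theorem}

To prove Theorem~\ref{thm:height} we cut each word into a prefix $u$ and a suffix $v$. We weight the pair $(u,v)$ by the commutative generating function of the words that can follow $u$. The weight depends only on the language, so the resulting series for the two automata agree almost up to the length of a shortest distinguishing word. By determinism, these series satisfy a small linear system whose coefficients are noncommutative series multiplied by functions on an algebraic curve. The degree of the curve then limits the order of vanishing of the weights along a shortest distinguishing word. That order is at least the stack height.

With acceptance by final state the bottom of the stack may have no effect on the language. For Theorem~\ref{thm:main} we therefore cut the stack and put variables in place of its lower part. Either the variables remain observable and the stack stays low, or they can all be eliminated and the lower part can be discarded.

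Theorem~\ref{thm:main} also applies to probabilistic systems, defined in Section~\ref{sec:applications}.

\begin{corollary}\label{cor:prob}
Equivalence of deterministic real-time probabilistic pushdown generators lies in $\EXPSPACE$.
\end{corollary}

We do not settle multiplicity equivalence of arbitrary grammars, and our bounds do not cover DPDAs with $\varepsilon$-moves.

\subsection{Related Work}

Equivalence of real-time DPDAs was shown decidable by Oyamaguchi, Honda and Inagaki~\cite{OHI} for acceptance by empty stack, and by Romanovskii~\cite{Rom} and Oyamaguchi~\cite{Oya} in general. S\'enizergues~\cite{Sen01} proved decidability for all DPDAs, and Stirling~\cite{Sti} obtained a primitive recursive bound, which places the problem in $\mathbf{TOWER}$~\cite{Jan14,JS}. That analysis depends on the length of words avoiding Zimin patterns, which is non-elementary~\cite{CG}. Much better bounds are known for simple grammars~\cite{HJM}, one-counter automata~\cite{BGJ}, and automata making a fixed number of turns~\cite{Sen03}.

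Several of our tools are borrowed. Balancing comes from~\cite{Sen01,Sti}. The representation by terms and the elimination of a variable by a cyclic substitution follow Jan\v{c}ar~\cite{Jan12}, and our reuse of earlier pairs resembles the algorithm of Hopcroft and Karp~\cite{HK71}. Linear algebra over Malcev--Neumann series was applied to multitape automata by Harju and Karhum\"aki~\cite{HK91}. Bounding the order of an algebraic series by a singly exponential degree is the method of~\cite{BCNSW}. Our contribution is the weighting and the height bound of Section~\ref{sec:heights}, together with their use in Section~\ref{sec:complexity}.

\section{Background}

\subsection{Automata}\label{sec:automata}

An automaton has a set of states $Q$, a stack alphabet $\Gamma$, an input alphabet $\Sigma$, and a set of \emph{accepting} pairs in $Q\times\Gamma$. For each $(p,X,a)\in Q\times\Gamma\times\Sigma$ it has exactly one rule
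\[ pX\xrightarrow{a}q\gamma \qquad (q\in Q,\ \gamma\in\Gamma^*,\ |\gamma|\le2). \]
The top of the stack is on the left. In $\EqRT$ we compare two configurations $p_1\bot$ and $p_2\bot$ of one automaton, where $\bot$ is a symbol that always remains at the bottom of the stack. A word is accepted if the state and top symbol that it leads to form an accepting pair.

Any instance can be brought to this form in polynomial time. One takes a disjoint union, adds $\bot$ and a rejecting sink, and uses the nonempty suffixes of the words pushed by the original rules as stack symbols.

We order words by length and then lexicographically, and write $\prec$ for this order. It is compatible with concatenation on both sides. We add a greatest element $\infty$, with $u\infty=\infty$.

Let $E_{pXq}$ be the set of words that lead from $pX$ to state $q$ with empty stack. For fixed $pX$ these sets are disjoint, and their union is prefix-free and does not contain $\varepsilon$. If $E_{pXq}$ is nonempty, its least element $e_{pXq}$ is called an \emph{exit word} of $pX$. Put
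\[ n:=|Q|,\qquad \ell:=n^2|\Gamma|,\qquad M:=2^\ell . \]
There are at most $\ell$ exit words, and each consists of a letter followed by at most two shorter exit words. Hence all have length less than $M$.

\subsection{Terms}

A \emph{graph} has finitely many nodes and may have cycles. A node is either a variable, or has a label $pX$ and one successor for each $q$ with $E_{pXq}\neq\emptyset$. A \emph{term} is a node of a graph, and terms with the same unfolding are identified. A term is \emph{closed} if no variable occurs in its unfolding.

For a $Q$-tuple $\beta$ of terms, $pX(\beta)$ is the term with label $pX$ and successors $\beta_q$. The components with $E_{pXq}=\emptyset$ are ignored, and we fill them in arbitrarily when convenient. Write $X\beta$ for the tuple $(pX(\beta))_{p\in Q}$. Iterating gives a tuple $\gamma\beta$ for each $\gamma\in\Gamma^*$, whose $q$-th component we write $q\gamma\beta$.

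Letters, and hence words, act on terms by
\[ pX(\beta)\cdot a:=q\gamma\beta \ \text{ if } pX\xrightarrow{a}q\gamma, \qquad x\cdot a:=x \]
for variables $x$. Thus a term is closed precisely when no word leads it to a variable. The \emph{output} $\out(pX(\beta))$ is $1$ if $(p,X)$ is accepting and $0$ otherwise, and $\out(x):=x$.

A word $w$ \emph{distinguishes} $U$ and $V$ if $\out(U\cdot w)\ne\out(V\cdot w)$. The \emph{witness} $\delta(U,V)$ is the least such word. If there is none then $\delta(U,V):=\infty$ and the terms are \emph{equivalent}. Words and substitutions act on pairs componentwise. A substitution is closed if it maps all variables to closed terms. We use four basic facts.
\begin{enumerate}
\item[(F1)] $\delta(U,W)\succeq\min\{\delta(U,V),\delta(V,W)\}$, with equality if the two arguments of the minimum differ.
\item[(F2)] $\delta(U,V)\preceq u\,\delta(U\cdot u,V\cdot u)$, with equality if $u$ is a prefix of $\delta(U,V)$.
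\item[(F3)] Let $\sigma,\sigma'$ be closed, with $c:=\min_x\delta(x\sigma,x\sigma')\ne\infty$. Then $\delta(T\sigma,T\sigma')\succeq c$, strictly if $T$ is not a variable.
\item[(F4)] $\delta(U\sigma,V\sigma)\succeq\delta(U,V)$.
\end{enumerate}
The first two are immediate. For (F3), a word distinguishing $T\sigma$ and $T\sigma'$ must lead $T$ to some variable $x$ and then distinguish $x\sigma$ and $x\sigma'$. For (F4), suppose that $U$ and $V$ have equal outputs on all prefixes of $w$. Along $w$ they either reach no variable or reach the same variable at the same time, so $w$ distinguishes no instance of the pair.

Let $T$ be a node of a graph. Unless it is a variable, $T\cdot u$ has the form $q\gamma\beta$. Here $\beta$ is the successor tuple of the last node of the graph visited while reading $u$, and $\gamma\ne\varepsilon$ is the stack built from the label of that node. We call $|\gamma|$ the \emph{height} of $T\cdot u$; variables have height $0$. Each letter increases the height by at most one, and a term of height $h$ needs at most $nh$ additional nodes. As the automaton is real-time, \emph{at least $h$ letters are needed to lead a term of height $h$ to a variable}.

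\subsection{Algebraic Series and Their Poles}\label{sec:curve}

The series $y_{pXq}:=\sum_{w\in E_{pXq}}z^{|w|}$ satisfy a system of $\ell$ equations of degree at most $3$. Namely, $y_{pXq}$ is $z$ times a sum over the rules $pX\xrightarrow{a}p'\gamma$. The summand is $1$ or $0$ if $\gamma=\varepsilon$, according as $p'=q$ or not; it is $y_{p'Yq}$ if $\gamma=Y$; and it is $\sum_{q'}y_{p'Yq'}y_{q'Zq}$ if $\gamma=YZ$.

Let $\F\subseteq\C((z))$ be the field generated over $\C$ by $z$ and these series. It is an algebraic function field in one variable; see~\cite{Sticht} for the standard facts used below. Let $\mathfrak D$ be the least effective divisor that bounds the poles of $z$ and of all $y_{pXq}$.

The degree of $\mathfrak D$ is the degree of the curve in $\C^{\ell+1}$ parametrised by $(z,(y_{pXq}))$. The Jacobian of the system has rank $\ell$ at the origin, so this curve is an irreducible component of the set of solutions. By B\'ezout's inequality~\cite{Heintz}, the degree of a component is at most the product of the degrees of the equations. Thus
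\[ \deg\mathfrak D\le\kappa:=3^\ell . \]

Let $\cL_k$ be the space of functions in $\F$ with poles bounded by $k\mathfrak D$. It contains $1,z,\dots,z^k$, and
\begin{equation}\label{eq:dim}
\dim\cL_k\ge k+1,\qquad \dim\cL_{k+1}\le\dim\cL_k+\kappa .
\end{equation}
A nonzero function has as many zeros as poles. Hence, for the valuation $v_{\mathfrak p}$ at any place $\mathfrak p$,
\begin{equation}\label{eq:val}
|v_{\mathfrak p}(c)|\le k\kappa\qquad(0\ne c\in\cL_k).
\end{equation}
The order $\ord_z$ of a series in $z$ is one of these valuations.

\subsection{Malcev--Neumann Series}

Let $\G$ be a group with a total order invariant under multiplication on both sides. For any field $\mathbb K$, the formal sums $\sum_{g\in\G}c_g\,g$ with $c_g\in\mathbb K$ and well-ordered support form a skew field $\mathbb K((\G))$. Each coefficient of a product is a finite sum~\cite{Neu}.

We multiply pairs of words by
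\begin{equation}\label{eq:product}
(u,v)(u',v'):=(u'u,\,vv').
\end{equation}
Reversing the first word embeds this monoid in the direct square $\G$ of the free group on $\Sigma$. Total length extends to a homomorphism $g\mapsto|g|$ from $\G$ to $\mathbb Z$. Free groups admit invariant total orders, and hence so does $\G$. We compare elements of $\G$ by $|g|$ first and break ties by such an order. The pairs of words then form a well-ordered subset. A series supported on this subset is called a \emph{power series}.

For nonzero $A\in\F((\G))$, let $\ord A$ be the least $|g|$ in its support. Then $\ord(AB)=\ord A+\ord B$. Let $\cS_k$ be the set of series all of whose coefficients lie in $\cL_k$. It is a left vector space of dimension $\dim\cL_k$ over the skew field $\U:=\C((\G))=\cS_0$, and $\cS_k\cS_{k'}\subseteq\cS_{k+k'}$.

\section{Heights Along a Shortest Distinguishing Word}\label{sec:heights}

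Put $m:=n^2(n+1)|\Gamma|+1$ and $K:=9m\kappa^5=2^{O(\ell)}$. This section proves the following.

\begin{proposition}\label{prop:height}
Let $U,V$ be nodes of a graph with $s$ nodes, and let $w$ be a shortest word distinguishing them. There is a prefix $u$ of $w$ such that
\begin{enumerate}
\item $U\cdot u'$ and $V\cdot u'$ have height at most $3Ks$ for all prefixes $u'$ of $u$, and
\item either $u=w$, or both $U\cdot u$ and $V\cdot u$ are closed.
\end{enumerate}
\end{proposition}

\subsection{A Zero Estimate over a Skew Field}

The bound in the next lemma does not depend on $\ord\Theta$, which in our application is the unknown quantity.

\begin{lemma}\label{lem:zero}
Let $\mathbf a$, $J$, $\mathbf b$ be matrices of power series, of sizes $1\times m$, $m\times m$ and $m\times1$. Suppose that $\mathbf a$ and $J$ have entries in $\cS_1$, that $\mathbf b$ has entries in $\cS_s$, and that $J$ has zero constant term. Let $c\ne0$ be the coefficient of $g$ in
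\[ \Theta:=\mathbf a\,(I-J)^{-1}\mathbf b, \]
where $|g|\le\ord\Theta+j$. Then $\ord_z c\le\kappa^2(2j+2m\kappa+s)$.
\end{lemma}

\begin{proof}
Put $k:=m\kappa$ and consider the left $\U$-linear map
\[ \cS_k\times\cS_k^{\,m}\to\cS_{k+1}^{\,m},\qquad (A,\boldsymbol\lambda)\mapsto A\mathbf a-\boldsymbol\lambda(I-J). \]
By~\eqref{eq:dim} we have $(m+1)\dim\cL_k>m\dim\cL_{k+1}$, so the kernel has a nonzero element $(A,\boldsymbol\lambda)$. Since $I-J$ is invertible, $A\ne0$. Therefore
\[ A\Theta=B,\quad\text{where }A\in\cS_k\text{ and }B:=\boldsymbol\lambda\mathbf b\in\cS_{k+s}. \]

Fix a place $\mathfrak p$. Give a nonzero monomial $c_h h$ the \emph{weight} $|h|+v_{\mathfrak p}(c_h)/(2\kappa)$. Expanding $(I-J)^{-1}=\sum_iJ^i$ shows that the coefficient of $h$ in $\Theta$ lies in $\cL_{|h|+s+1}$. By~\eqref{eq:val}, the weights in each of $A$, $\Theta$ and $B$ are bounded below. As they lie in $\frac1{2\kappa}\mathbb Z$, each of these series has a least weight, denoted by $\omega(\cdot)$.

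We claim that $\omega(B)=\omega(A)+\omega(\Theta)$. The inequality $\ge$ is clear. Let $h_1$ and $h_2$ be the least group elements carrying the least weight in $A$ and $\Theta$ respectively. In any other factorisation $h_1h_2=h_1'h_2'$ we have $h_1'<h_1$ or $h_2'<h_2$, so its contribution is zero or has larger weight. The monomial of $B$ at $h_1h_2$ therefore has weight exactly $\omega(A)+\omega(\Theta)$.

By~\eqref{eq:val}, $\omega(B)\ge\ord B-(k+s)/2$ and $\omega(A)\le\ord A+k/2$. Subtracting gives
\[ \omega(\Theta)\ge\ord\Theta-k-s/2 . \]
For the monomial $c\,g$ this yields $v_{\mathfrak p}(c)\ge-\kappa(2j+2k+s)$. The poles of $c$ lie in the support of $\mathfrak D$, which has at most $\kappa$ places. Counted with multiplicity, $c$ thus has at most $\kappa^2(2j+2k+s)$ poles, and equally many zeros.
\end{proof}

\subsection{Weighting a Cut by a Generating Function}

For a term $T$, let $r_T:=\sum_w z^{|w|}$, summed over the words $w$ such that $T\cdot w$ is a variable and no proper prefix of $w$ has this property. We have
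\begin{equation}\label{eq:r}
r_x=1,\qquad r_{pX(\beta)}=\sum_q y_{pXq}\,r_{\beta_q}.
\end{equation}
The series $r_T$ is zero exactly when $T$ is closed. Otherwise $\ord_z r_T$ is the length of a shortest word leading $T$ to a variable.

Fix a graph with $s$ nodes. On its nodes, \eqref{eq:r} is a linear system with coefficients in $\cL_1$. Its determinant $\Delta\in\cL_s$ has constant term $1$. By Cramer's rule, $\Delta r_T\in\cL_s$ for every node $T$.

For a set $O$ of outputs and a node $T$, define the power series
\[ \Theta_T:=\sum_{u,v\,:\ \out(T\cdot uv)\in O} r_{T\cdot u}\,(u,v). \]

\begin{lemma}\label{lem:linear}
For all nodes $U,V$ and every set $O$, the series $\Delta(\Theta_U-\Theta_V)$ has the form required in Lemma~\ref{lem:zero}.
\end{lemma}

\begin{proof}
For a language $E$, write $(E,\varepsilon):=\sum_{u\in E}(u,\varepsilon)$, and similarly $(\varepsilon,E)$. For a term $T$, let $\varphi_T$ be the sum of all $(\varepsilon,v)$ with $\out(T\cdot v)\in O$. Then
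\begin{equation}\label{eq:phi}
\varphi_{pX(\beta)}=(\varepsilon,C_{pX})+\sum_q(\varepsilon,E_{pXq})\,\varphi_{\beta_q},
\end{equation}
where $C_{pX}$ consists of the words that lead $pX$ to an output in $O$ without emptying the stack.

For a tuple $\beta$, let $t(\beta)$ be the column of length $(n+1)n$ with entries $\varphi_{\beta_q}r_{\beta_{q'}}$ and $r_{\beta_{q'}}$, for $q,q'\in Q$. By~\eqref{eq:r} and~\eqref{eq:phi},
\[ t(X\beta)=R_X\,t(\beta) \]
for a matrix $R_X$ that does not depend on $\beta$. Its entries lie in $\cS_1$ and are supported on pairs $(\varepsilon,v)$, so they commute with all $(u,\varepsilon)$. Extend $R$ multiplicatively to stack words, and let $\mathbf e_q$ be the unit row selecting the entry $\varphi_{\beta_q}r_{\beta_q}$.

Define the row
\[ \Phi_{pX}:=\sum_u (u,\varepsilon)\,\mathbf e_qR_\gamma , \]
where $u$ ranges over the words that lead $pX$ to a configuration $q\gamma$ without emptying the stack. Split off the first letter of $u$ and use~\eqref{eq:product}. We find that $\Phi_{pX}$ is the sum of $\mathbf e_pR_X$ and of the following terms. Each rule $pX\xrightarrow{a}p'Y$ contributes $\Phi_{p'Y}\,(a,\varepsilon)$, and each rule $pX\xrightarrow{a}p'YZ$ contributes
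\[ \Phi_{p'Y}R_Z\,(a,\varepsilon)+\sum_q\Phi_{qZ}\,(aE_{p'Yq},\varepsilon). \]
Concatenate the rows $\Phi_{pX}$ and append an entry $1$. The resulting row $\Phi$ has length $m$ and satisfies $\Phi=\mathbf a+\Phi J$, with $\mathbf a$ and $J$ as in Lemma~\ref{lem:zero}. Hence $\Phi=\mathbf a(I-J)^{-1}$.

For a variable $x$ we have $\Theta_x\in\cS_0$. For a node $T=pX(\beta)$,
\[ \Theta_T=\Phi_{pX}\,t(\beta)+\sum_q\Theta_{\beta_q}\,(E_{pXq},\varepsilon). \]
Thus the row $\boldsymbol\theta:=(\Delta\Theta_T)_T$, indexed by the nodes, satisfies $\boldsymbol\theta=\Phi W+\boldsymbol\theta W'$ for matrices $W,W'$ of power series. Here $W$ has entries in $\cS_s$, while $W'$ has entries in $\cS_0$ and zero constant term. So $\boldsymbol\theta=\Phi W(I-W')^{-1}$. Take for $\mathbf b$ the difference of the columns of $W(I-W')^{-1}$ indexed by $U$ and $V$.
\end{proof}

\subsection{The Bound on the Height}

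\begin{proof}[Proof of Proposition~\ref{prop:height}]
Let $d:=|w|$ and $j:=\kappa^2(2m\kappa+s)$. Then $j\le3m\kappa^3s\le Ks$ and $\kappa^2(2j+2m\kappa+s)\le Ks$. We apply Lemmas~\ref{lem:zero} and~\ref{lem:linear} twice.

First let $O$ contain all outputs. The coefficient of $(u,v)$ in $\Delta(\Theta_U-\Theta_V)$ is then $\Delta(r_{U\cdot u}-r_{V\cdot u})$. Suppose that this is nonzero for some $u$, and take $u$ shortest. Then the series has order $|u|$, and Lemma~\ref{lem:zero} applied to $(u,\varepsilon)$ gives $\ord_z(r_{U\cdot u}-r_{V\cdot u})\le j$. Some word of length at most $j$ must therefore distinguish $U\cdot u$ and $V\cdot u$, whence $d\le|u|+j$. We conclude that
\begin{equation}\label{eq:same}
r_{U\cdot u}=r_{V\cdot u}\qquad\text{whenever }|u|<d-j.
\end{equation}

Next let $O:=\{\out(U\cdot w)\}$. By~\eqref{eq:same} and the minimality of $d$, all coefficients of $\Delta(\Theta_U-\Theta_V)$ at pairs of total length less than $d-j$ vanish. Write $w=uv$ with $|u|<d-j$. The coefficient of $(u,v)$ is $\Delta\, r_{U\cdot u}$. If it is zero, then $U\cdot u$ and $V\cdot u$ are both closed, by~\eqref{eq:same}. Otherwise Lemma~\ref{lem:zero} gives
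\[ \ord_z r_{U\cdot u}=\ord_z r_{V\cdot u}\le Ks, \]
so both terms have height at most $Ks$.

If both terms are closed after some prefix of length less than $d-j$, choose the shortest such prefix. Up to that point the heights are at most $Ks+1$. Otherwise choose $w$ itself. The heights are then at most $Ks+j+1\le3Ks$.
\end{proof}

\section{Complexity of $\EqRT$}\label{sec:complexity}

\subsection{Refutations}

For a closed term $V$, define the \emph{balanced pair} with \emph{pivot} $V$ by
\[ \bal{pX}{V}:=\bigl(pX((V\cdot e_{pXq})_q),\ V\bigr). \]

A \emph{store} is a graph without variables, together with a list of at most $n+2$ pairs of nodes. Its size is its number of nodes. We allow the following \emph{moves}, which add nodes as needed.
\begin{enumerate}
\item Copy a pair, delete a pair, or swap the sides of a pair.
\item Replace $(U,V)$ by $(U\cdot a,V\cdot a)$ for a letter $a$.
\item Replace $(pX(\beta),V)$ by $\bal{pX}{V}$.
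\item For a listed pair $(\nu,\nu')$, redirect to $\nu'$ any set of edges into $\nu$ and of occurrences of $\nu$ in other listed pairs.
\item Change the graph without changing the unfoldings of the listed pairs.
\end{enumerate}

\begin{lemma}\label{lem:sound}
If all listed pairs are equivalent, they remain so after any move.
\end{lemma}

\begin{proof}
Only moves 3 and 4 need comment. In move 3, the term $\beta_q=pX(\beta)\cdot e_{pXq}$ is equivalent to $V\cdot e_{pXq}$. For move 4, the outputs of a node on words of length at most $k$ are determined by its label and by the outputs of its successors on shorter words. By induction on $k$, redirecting edges to an equivalent node changes the outputs of no node.
\end{proof}

The rest of the section establishes a converse with small stores.

\begin{proposition}\label{prop:refute}
Suppose that $w:=\delta(p_1\bot,p_2\bot)\ne\infty$. From the pair $(p_1\bot,p_2\bot)$ there is a sequence of moves, through stores of size $2^{O(n^2\ell)}$, in which every suffix of $w$ occurs as the witness of a listed pair.
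\end{proposition}

We single out one listed pair as the \emph{main pair}. We say that we \emph{advance} from $P$ to $P'$ if we turn the main pair $P$ into $P'$ by moves, $\delta(P')$ is a suffix of $\delta(P)$, and all intermediate suffixes occur as witnesses on the way. By (F2), reading a prefix of the witness letter by letter is an advance.

\subsection{Balancing}

In this subsection all terms are closed. Put $L:=2M+1$.

\begin{lemma}\label{lem:balance}
Let $w=\delta(pX(\beta),V)\ne\infty$. If no exit word of $pX$ is a prefix of $w$, then $\bal{pX}{V}$ has witness $w$.
\end{lemma}

\begin{proof}
Put $\beta'_q:=V\cdot e_{pXq}$. By (F2) and the hypothesis, $w\prec e_{pXq}\,\delta(\beta_q,\beta'_q)$. A word distinguishing $pX(\beta)$ and $pX(\beta')$ consists of a word in some $E_{pXq}$ followed by a word distinguishing $\beta_q$ and $\beta'_q$. It is therefore greater than $w$. Now apply (F1).
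\end{proof}

\begin{lemma}[Descent]\label{lem:descent}
From an inequivalent pair $(U,V)$ we can advance to a balanced pair with pivot $W\cdot u$, where $W$ is a subterm of $U$ or $V$ and $|u|<M$. The sides of all earlier pairs on the way have this form too.
\end{lemma}

\begin{proof}
Let $w$ be the witness. Starting at $U$, repeat the following step. If an exit word of the current label is a prefix of the unread part of $w$, read it and pass to the corresponding successor. This process stops after reading some number $t_U\le|w|$ of letters. Define $t_V$ likewise, and swap the sides if necessary so that $t_U\le t_V$.

Read the first $t_U$ letters of $w$. Throughout, each side is a subterm acted on by a proper prefix of an exit word, or by $\varepsilon$. At the end, Lemma~\ref{lem:balance} applies.
\end{proof}

\begin{lemma}[Step]\label{lem:step}
Suppose that $\bal{pX}{V}$ has witness $w\notin\{\varepsilon,\infty\}$. For some prefix $u$ of $w$ with $1\le|u|\le L$, we can advance along $u$ either to a balanced pair with pivot $V\cdot u$, or to a pair $(V\cdot e,V\cdot u)$ with $e$ an exit word.
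\end{lemma}

\begin{proof}
After the first letter, the left side consists of at most two stack symbols over the tuple $(V\cdot e_{pXq})_q$. Remove these symbols by reading exit words, for as long as the witness allows. If all are removed, the left side is some $V\cdot e$. Otherwise apply Lemma~\ref{lem:balance}.
\end{proof}

\subsection{Eliminating Variables}

Let $x$ be a variable and $H\ne x$ a term. Write $[x:=H]$ for the substitution that redirects all edges into $x$, including those inside $H$, to the root of $H$. It removes $x$ from the graph.

\begin{lemma}\label{lem:eliminate}
Let the pair $P$ have witness $\pi$, and let $P\cdot\pi=(x,H)$. Let $\sigma$ be closed, with $w:=\delta(P\sigma)\ne\infty$. If $\pi$ is not a prefix of $w$, then $\delta(P[x:=H]\sigma)=w$.
\end{lemma}

\begin{proof}
Let $\sigma':=[x:=H]\sigma$. It agrees with $\sigma$ on the other variables, and $x\sigma'=H\sigma'$. We may assume that $c:=\delta(x\sigma,x\sigma')\ne\infty$. We have $\delta(H\sigma,H\sigma')\succ c$, by (F3) or because $H$ is another variable. So $\delta(x\sigma,H\sigma)=c$ by (F1).

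Neither side of $P$ reaches a variable on a proper prefix of $\pi$, since both sides would then stay at that variable. Hence $P\sigma\cdot\pi=(x\sigma,H\sigma)$. By (F2) and the hypothesis, $w\prec\pi c$.

It suffices to show that a word $v\preceq w$ distinguishes $P\sigma$ if and only if it distinguishes $P\sigma'$. If no prefix of $v$ distinguishes $P$, then $v$ distinguishes neither. So suppose that some prefix does, and let $T$ be either side of $P$. We show that $T\sigma$ and $T\sigma'$ have the same output on $v$.

This is clear unless $v=v'v''$, where $T$ first reaches $x$ after $v'$. In that case some prefix of $v'$ distinguishes $P$, as otherwise both sides would stay at $x$. So $v'\succeq\pi$. Since $v\prec\pi c$, it follows that $v''\prec c$. Thus $v''$ does not distinguish $x\sigma$ and $x\sigma'$.
\end{proof}

Put $\Lambda:=(7nK)^{n+1}=2^{O(n\ell)}$.

\begin{lemma}\label{lem:dichotomy}
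Let $P$ be a pair of nodes in a graph with $s$ nodes and at most $n$ variables. Let $\sigma$ be closed, with $w:=\delta(P\sigma)\ne\infty$. Let $u^*$ be the shortest prefix of $w$ that leads a side of $P$ to a variable, or $w$ if there is none. Then one of the following holds.
\begin{enumerate}
\item[(a)] Both sides of $P$ have height at most $\Lambda s$ along $u^*$.
\item[(b)] From $P\sigma$ we can advance to a pair that fits in a graph with at most $\Lambda s$ nodes. This uses one auxiliary pair and at most $\Lambda s$ nodes besides those of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct substitution instances $P_0=P,P_1,\dots$ of $P$. The pair $P_i$ has at most $n-i$ variables and at most $s_i:=(7nK)^is$ nodes, and $\delta(P_i\sigma)=w$. Its witness $\pi$ satisfies $\pi\preceq w$ by (F4). If neither side of $P_i\cdot\pi$ is a variable, then $\pi$ distinguishes $P_i\sigma$, and so $\pi=w$.

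Apply Proposition~\ref{prop:height} to $P_i$ and $\pi$, obtaining a prefix $u$. Reading $u$ needs at most $s_i+6nKs_i\le s_{i+1}\le\Lambda s$ nodes. There are three cases.

\emph{Both sides of $P_i\cdot u$ are closed.} Then $\pi=w$. We advance along $u$, after which the nodes of $\sigma$ are no longer reachable from the main pair. This gives (b).

\emph{We have $u=\pi$, and $\pi$ is a prefix of $w$.} Either $\pi=w$, or a side of $P_i$, and hence of $P$, reaches a variable along $\pi$. So $u^*$ is a prefix of $\pi$. The heights for $P$ and $P_i$ agree until $P$ reaches a variable. This gives (a).

\emph{We have $u=\pi$, and $\pi$ is not a prefix of $w$.} Up to symmetry, $P_i\cdot\pi=(x,H)$ for a variable $x$. Put $P_{i+1}:=P_i[x:=H]$. By Lemma~\ref{lem:eliminate}, $\delta(P_{i+1}\sigma)=w$. To obtain $P_{i+1}\sigma$ by moves, copy the main pair and read $\pi$ in the copy, giving $(x\sigma,H\sigma)$. Then redirect the edges that stand for occurrences of $x$, and delete the copy.

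The last case removes a variable, so it occurs at most $n$ times.
\end{proof}

\subsection{The Space and Length Bounds}

\begin{proof}[Proof of Proposition~\ref{prop:refute}]
We advance the main pair, and stop as soon as its witness is $\varepsilon$. Put
\[ h_{\max}:=3L\,(9n^2\Lambda)^{2n+2},\qquad N:=6n^2\Lambda\,h_{\max}=2^{O(n^2\ell)}. \]

\emph{Epochs.} The sequence of moves is divided into epochs. At the start of an epoch the store is a graph $\cB$ with at most $N$ nodes, and only the main pair is listed. Whenever case (b) of Lemma~\ref{lem:dichotomy} arises below, we advance to the pair it provides, delete everything else, and start a new epoch. The lemma will always be used with $\Lambda s\le N$. We describe an epoch on the assumption that case (a) holds each time.

Call a term \emph{$h$-plain} if it has the form $q\gamma\beta$, where $|\gamma|\le h$ and $\beta$ is a tuple of nodes of $\cB$. If $T$ is $h$-plain and $h\ge1$, then so are its subterms, and $T\cdot u$ is $(h+|u|)$-plain.

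We first read one letter and apply Descent. This gives a balanced pair with an $L$-plain pivot. While the pivot is $L$-plain we apply Step, followed by Descent if Step does not return a balanced pair. The new pivot is $3L$-plain. If it is not $L$-plain, it has the form $q\gamma\beta$ with $L<|\gamma|\le3L$, and we begin a \emph{climb} over this tuple $\beta$.

\emph{The invariant of a climb.} A climb consists of stages. At the start of a stage with bound $h$:
\begin{itemize}
\item the main pair is $\bal{pX}{q\gamma\beta}$ with $L<|\gamma|\le h$;
\item for each $i$ in a set $S\subseteq Q$, the list contains an \emph{entry} $(\beta_i,\,p_i\gamma_i\beta)$ with $1\le|\gamma_i|\le h$;
\item the witness of each entry is strictly greater than that of the main pair.
\end{itemize}
Initially $S=\emptyset$ and $h=3L$.

Define a tuple $\xi$ of possibly cyclic terms by
\[ \xi_i=p_i\gamma_i\xi\quad(i\in S),\qquad \xi_i=x_i\quad(i\notin S), \]
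with distinct variables $x_i$. Let $\sigma$ map $x_i$ to $\beta_i$. We claim that $c:=\min_i\delta(\beta_i,\xi_i\sigma)$ exceeds the witness of the main pair. Otherwise the minimum is finite and attained at some $i\in S$. But $\delta(\beta_i,p_i\gamma_i\beta)\succ c$ by the invariant, and $\delta(p_i\gamma_i\beta,\xi_i\sigma)\succ c$ by (F3). This contradicts (F1).

By (F1) and (F3) we may therefore exchange $\beta$ and $\xi\sigma$ beneath the stack words of the main pair, at any time during the stage, without changing its witness. The exchange is carried out by move 4. For each $i\in S$, take the references to the $i$-th component of the tuple at the bottom of these stack words and of the words $\gamma_{i'}$ in the entries. Redirect them from the left side of the $i$-th entry to its right side, or back.

\emph{First phase.} The aim is to reach a pair of two stack words over $\beta$. Let $w'$ be the current witness and $V:=q\gamma\beta$. Since $|\gamma|>M$, the successors of the left side of the main pair are stack words over $\beta$. Let $P$ be the main pair with $\xi$ in place of $\beta$. Its graph has $s\le6n^2h$ nodes. Apply Lemma~\ref{lem:dichotomy} to $P$ and $\sigma$, obtaining a prefix $u^*$ of $w'$.

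Consider what repeated applications of Step would do. They give balanced pairs with pivots $V\cdot u_0,\dots,V\cdot u_k$, for increasing prefixes $\varepsilon=u_0,\dots,u_k$ of $w'$. Take the first $k$ such that $u_k=w'$, or the stack word of $V\cdot u_k$ over $\beta$ has length at most $L$, or the next Step has its second outcome. Each Step reads at most $L$ letters, so the stack word of $V$ is not emptied along $u_k$.

Suppose that $u_k$ is a prefix of $u^*$. Then we perform these Steps. By (a), the stack words of the pivots have length at most $h+\Lambda s$. If the last pivot is $L$-plain, the climb ends and we delete the entries. Otherwise one more Step gives a pair of stack words over $\beta$.

Suppose instead that $u^*$ is a proper prefix of $u_k$. Then it is the left side of $P$ that reaches a variable after $u^*$. We exchange $\beta$ for $\xi\sigma$, read $u^*$, and exchange back. By (a), the heights on the way are at most $\Lambda s$. The result is a pair $(\beta_i,V\cdot u^*)$.

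If the climb has not ended, in both cases the main pair is now
\[ (q_1\alpha_1\beta,\ q_2\alpha_2\beta),\qquad |\alpha_1|,|\alpha_2|\le h':=8n^2\Lambda h . \]

\emph{Second phase.} Apply Lemma~\ref{lem:dichotomy} to $(q_1\alpha_1\xi,q_2\alpha_2\xi)$ and $\sigma$. The graph has at most $6n^2h'$ nodes, and each is a stack word of length at most $h'$ over $\xi$. Exchange $\beta$ for $\xi\sigma$ and read the new prefix $u^*$. By (a), all terms on the way are stack words over $\xi$ of length at most $h'':=8n^2\Lambda h'$.

Unless the witness is exhausted, one side is now a variable $x_i$ with $i\notin S$. The other side is a variable or has the form $p'\gamma'\xi$ with $\gamma'\ne\varepsilon$. Exchange back. In the latter case the main pair is, up to symmetry, $(\beta_i,p'\gamma'\beta)$. We then copy it as a new entry and add $i$ to $S$.

In both cases we read one letter, so that all entries have witnesses strictly greater than that of the main pair. Then we apply Descent. The new pivot is either $(M+1)$-plain or a stack word over $\beta$ of length at most $h''+M$. If it is $L$-plain, the climb ends and we delete the entries. This always happens when both sides were variables. Otherwise a new stage begins, with a larger set $S$ and with bound $(9n^2\Lambda)^2h\ge h''+M$.

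\emph{Conclusion.} As $|S|\le n$, a climb has at most $n+1$ stages, so all the bounds $h,h',h''$ are at most $h_{\max}$. When a climb ends, the main pair is balanced with an $L$-plain pivot, and the epoch continues from there. Deleting unreachable nodes as we go, the store always consists of $\cB$ and $O(nN)$ further nodes. It lists at most $n$ entries, the main pair and one auxiliary pair. Every epoch, every Step and every stage completed within an epoch reads a letter of the witness. The witness therefore eventually becomes $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N'=2^{O(n^2\ell)}=2^{O(|Q|^4|\Gamma|)}$ bound the stores in Proposition~\ref{prop:refute}. A nondeterministic machine starts from $(p_1\bot,p_2\bot)$ and guesses moves through stores of size at most $N'$. It accepts when the two sides of a listed pair have different outputs. Each move can be checked in space polynomial in $N'$ and the input size. By Lemma~\ref{lem:sound} and Proposition~\ref{prop:refute}, the machine accepts exactly the inequivalent instances. By Savitch's theorem, $\EqRT\in\EXPSPACE$.

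For the length bound, the $|w|+1$ suffixes of the witness $w$ are witnesses of distinct pairs in graphs with at most $N'$ nodes. There are $2^{O(nN'\log N')}$ such pairs.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Acceptance by Empty Stack}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Let $p_1X_1$ and $p_2X_2$ be the initial configurations. Declare no pair accepting, and consider the graph with the three nodes $x$, $U=p_1X_1(x,\dots,x)$ and $V=p_2X_2(x,\dots,x)$.

A word leads $U$ to $x$ exactly when one of its prefixes is accepted from $p_1X_1$, and likewise for $V$. Both languages are prefix-free. The shortest words distinguishing $U$ and $V$ are therefore the shortest words in their symmetric difference. Such a word $w$ leads one side to $x$, so the two sides are never both closed along $w$. By Proposition~\ref{prop:height}, both stacks have height at most $9K=2^{O(\ell)}$ along all of $w$.
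\end{proof}

\subsection{Probabilistic Generators}

A \emph{deterministic real-time probabilistic pushdown generator} is an automaton as in Section~\ref{sec:automata}, with an initial configuration $p\bot$ and a rational probability distribution on $\Sigma$ for each state and top symbol. It repeatedly draws a letter, emits it, and applies the corresponding rule. Two generators are equivalent if every finite word has the same probability of being a prefix of their outputs.

\begin{proof}[Proof of Corollary~\ref{cor:prob}]
Two generators are equivalent if and only if their next-letter distributions agree after every word of positive probability. Use as input letters the pairs $(a,c)$, where $a\in\Sigma$ and $c$ is a positive probability occurring in either generator. On reading $(a,c)$, apply the rule for $a$ if $a$ currently has probability $c$, and otherwise go to a rejecting sink. Let all other configurations accept. The two resulting real-time DPDAs are equivalent exactly when the generators are, so Theorem~\ref{thm:main} applies.
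\end{proof}

\section{Discussion}

The degree of a commutative algebraic system has given us a singly exponential space bound for an equivalence problem on noncommuting letters. We know of no lower bound for $\EqRT$ beyond $\mathbf P$-hardness. In particular, we do not know whether a singly exponential bound holds for the length of a shortest distinguishing word.

The proof uses the real-time assumption to convert a bound on the distance to a variable into a bound on the stack height. It also uses it to keep short words from reaching the bottom of a tall stack. Both steps fail when $\varepsilon$-moves can pop long stack segments.

Determinism is needed in Lemma~\ref{lem:linear}. A prefix determines a single stack, so the product of two series describing its continuations still evolves linearly. For a general grammar that product involves pairs of different stacks. Decidability of multiplicity equivalence therefore remains beyond the present method.

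\end{document}
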